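# Hexagonal ice has strictly larger residual entropy than cubic ice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Onsager showed that the residual entropy of hexagonal ice is at least that of cubic ice. Whether the two are equal has remained open, and numerical work has pointed towards equality. We prove that the inequality is strict. More generally, every stacking of ice layers loses entropy at least in proportion to its fraction of cubic planes. Hence hexagonal ice is the unique maximiser among periodic stackings.

## 1. Introduction

An *ice state* of a 4-regular graph $G$ is an Eulerian orientation. The residual entropy is $\rho(G)=|V(G)|^{-1}\log \mathrm{EO}(G)$, where $\mathrm{EO}$ counts ice states.

Ordinary ice is a stack of honeycomb layers. A *layer of type $\pm$* has vertices $B_x,A_x$ for $x\in\mathbb Z^2$, and edges $B_xA_{x\pm d}$ for $d\in\{0,e_1,-e_2\}$. Given a word $\omega$ in $\{+,-\}$, let layer $z$ have type $\omega_z$, and join $A_x$ in layer $z$ to $B_x$ in layer $z+1$. These vertical edges form *plane $z$*, which is *cubic* if $\omega_z=\omega_{z+1}$. The two layer types are exchanged by $x\mapsto -x$, and also by reflection in a horizontal plane.

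Cubic ice Ic, hexagonal ice Ih and the polytype 4H have periods $+$, $+-$ and $++--$ respectively. For a cyclic word $\omega$ of length $H$, let $G_N(\omega)$ be the graph with $x\in(\mathbb Z/N)^2$, and let $\chi(\omega)$ be the fraction of cubic planes. The residual entropy of a periodic stacking is the limit of $\rho$ over these tori as $N,H\to\infty$.

**Previous results.** Onsager proved $\rho(\mathrm{Ic})\le\rho(\mathrm{Ih})$; see [1] for the argument and its history. Nagle's 1966 series [2] did not separate the two values, and neither did Kolafa's simulations [3]. Xu, Lin and Zhang [4] computed $\rho(\mathrm{Ih})=0.4104251(6)$ and $\rho(\mathrm{Ic})=0.4104248(14)$, which they present as evidence of equality. The spanning-tree estimate of Isaev, McKay and Zhang [5] is the same for both lattices, and they list the question of equality as open problem (c). The strongest rigorous comparison is due to Chen and Ran [6], who prove that Ih is a maximiser among all stackings. They leave strictness and uniqueness open.

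**Theorem 1.** *The number $\delta=\rho(\mathrm{Ih})-\rho(\mathrm{4H})$ is strictly positive. Uniformly over cyclic words $\omega$ of length $H$,*
$$\rho(G_N(\omega))\le \rho(\mathrm{Ih})-\delta\,\chi(\omega)+o(1)\qquad (N,H\to\infty).$$
*In particular $\rho(\mathrm{Ic})<\rho(\mathrm{Ih})$, and Ih is the only periodic stacking of maximal residual entropy.*

The proof uses no computer calculation. It argues by contradiction and gives no numerical lower bound on $\delta$.

**Outline.** If $\delta=0$, the boundary correlations of a half-space of cubic ice have a mirror symmetry that the lattice lacks (§§2–3). By a Lee–Yang property, this symmetry survives arbitrarily strong periodic boundary fields. We choose fields that freeze part of the crystal (§§4–5). There, defects move as explicit directed random walks, and the correlation of two defects violates the symmetry (§6).

**Tools.** Besides Vitali's convergence theorem and Hausdorff's moment theorem, we use the following.

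* **(T1)** Consider $\pm1$ spins with weight $\exp\sum_TJ_Ts_T$, where $s_T=\prod_{e\in T}s_e$ and $J_T\in[0,\infty]$. Griffiths' inequalities [7] give $\langle s_S\rangle\ge0$ and $\langle s_Ss_T\rangle\ge\langle s_S\rangle\langle s_T\rangle$, so correlations increase with $J$. If $J'\ge J$, Lebowitz's inequality [8] gives
$$\langle s_S\rangle'-\langle s_S\rangle\ge\big|\langle s_Ss_T\rangle'\langle s_T\rangle-\langle s_Ss_T\rangle\langle s_T\rangle'\big|.$$
* **(T2)** For a finite-range interaction on a subshift of finite type, the pressure is the maximum, over invariant measures, of entropy plus mean log-weight. Every maximiser is a Gibbs measure (Lanford–Ruelle; see [9, Chapters 3–4]).
* **(T3)** A polynomial is *stable* if it does not vanish when all variables lie in the open upper half-plane. Differentiating, or setting a variable to zero, gives a stable or zero polynomial. A stable quadratic form with nonnegative coefficients has exactly one positive eigenvalue [10].

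Stable polynomials and Lee–Yang theorems have been applied to orientations before; see [11, 12].

## 2. Boundary correlations

### 2.1 Three descriptions

A *region* $U$ is a finite 4-regular graph in which some edges, called *stubs*, have only one end. A finite vertex set of a lattice, with all incident edges, is a region.

Following Nagle [2], give each even subgraph $F$, possibly containing stubs, the weight $W(F)=3^{-\#\{v:\deg_Fv=2\}}$. Let $Y_U(S)$ be the total weight of those with stub set $S$, and put $c_U(S)=Y_U(S)/Y_U(\emptyset)$.

A *pairing* splits the four edges at each vertex into two pairs, and so decomposes $U$ into closed trails and stub-to-stub trails (compare [5, §5]). Give it probability proportional to $2^{\#\text{closed trails}}$. Orienting each trail by a fair coin gives a uniform ice state, because each ice state arises from $2^{|V|}$ pairings. An even subgraph $F$ is a union of trails in exactly $3^{|V|}W(F)$ pairings.

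Call a set of stubs *closed* if it contains both ends or neither end of each trail. Put $\epsilon_x=1$ if stub $x$ points out of its vertex, and $\epsilon_x=-1$ otherwise. The preceding observations give
$$\#\{\text{ice states}\}=2^{\#\text{stubs}/2}(3/2)^{|V|}Y_U(\emptyset),\qquad 
c_U(S)=\mathbb P(S\text{ closed})=\mathbb E\prod_{x\in S}(i\epsilon_x).\tag{1}$$

Next put spins on all edges and stubs, with vertex weight $1+\frac13\sum_{i<j}s_is_j+s_1s_2s_3s_4$. Expanding the product shows that $c_U(S)=\langle s_S\rangle_U$. This vertex weight is proportional to
$$\mathbf 1\{s_1s_2s_3s_4=1\}\exp\Big(\tfrac{\log3}{8}\sum_{i<j}s_is_j\Big),$$
so (T1) applies. Gluing two stubs adds an infinite ferromagnetic coupling. Thus $c_U(S)$ increases when $U$ is enlarged.

For fields $\theta_x$ on the stubs, define
$$Q_U(\theta)=\sum_Sc_U(S)\theta^S=\Big\langle\prod_x(1+\theta_xs_x)\Big\rangle_U=\mathbb E\prod_x(1+i\theta_x\epsilon_x).\tag{2}$$
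Write $\langle\cdot\rangle_U^\theta$ for the spin expectation reweighted by $\prod_x(1+\theta_xs_x)$.

*The polynomial $Q_U$ has no zeros when all $|\theta_x|<1$.* To see this, end each stub in a new leaf, and take the coefficient of $\prod_{v\in V}X_v^2$ in $\prod_{vw}(X_v+X_w)$. The result is a homogeneous stable polynomial in the leaf variables. It is therefore nonzero at the points $X_x=(1+i\theta_x)/(1-i\theta_x)$ of the right half-plane.

Gluing stubs $e,e'$ multiplies $\sum_S\theta^SY_U(S)$ by $1+\langle s_es_{e'}\rangle^\theta$, for fields on the other stubs. This factor lies in $[1,2]$ when $0\le\theta<1$. At $\theta=0$, superadditivity now shows that the residual entropy of a periodic stacking exists. Since $Y_U(S)\le Y_U(\emptyset)$, it equals $\log(3/2)$ plus the pressure per vertex of the even-subgraph model.

**Reduction of Theorem 1 to $\delta>0$.** Let $M$ be the transfer matrix of a $+$ layer, acting on the orientations of a plane. As in [1, 6], a $-$ layer has matrix $M^{\mathsf T}$. Taking traces of powers of $MM^{\mathsf T}$ and $M^2(M^2)^{\mathsf T}$ gives
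$$N^{-2}\log\|M\|\to2\rho(\mathrm{Ih}),\qquad N^{-2}\log\|M^2\|\to4\rho(\mathrm{4H}).$$
So $\delta\ge0$. A cyclic word contains $k\ge(\chi H-1)/2$ disjoint pairs of equal adjacent letters. Hence $\mathrm{EO}(G_N(\omega))\le2^{N^2}\|M^2\|^k\|M\|^{H-2k}$, which gives the inequality in Theorem 1. It remains to prove $\delta\ne0$.

### 2.2 Half-spaces

Fix a one-sided word $\omega=(\omega_1,\omega_2,\dots)$. The bottom stubs of its half-space are indexed by $\mathbb Z^2$. For finite $S\subset\mathbb Z^2$, let $c_\omega(S)=\sup_Uc_U(S)$, over regions of the half-space. The *slab* $U_{N,H}$ consists of the first $H$ layers with $x\in(\mathbb Z/N)^2$, with stubs at top and bottom. Fields will be placed only on bottom stubs.

**Lemma 2.** *Let $\Gamma\le\mathbb Z^2$ have finite index. Let $\theta$ range over $\Gamma$-periodic fields with $|\theta_x|<1$, and let $N\mathbb Z^2\subset\Gamma$. Both limits in*
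$$\lim_{H\to\infty}\lim_{N\to\infty}\langle s_S\rangle^\theta_{U_{N,H}}$$
*exist locally uniformly in $\theta$. At $\theta=0$ the inner limit is at most $c_\omega(S)$. A bijection of $\mathbb Z^2$ preserving $c_\omega$ and every coset of $\Gamma$ also preserves the double limit.*

*Proof.* Since $Q_U$ is multiaffine and zero-free, changing $\theta_x$ within the unit disc multiplies $|Q_U|$ by at most $2/(1-|\theta_x|)$. The correlation $\langle s_S\rangle_U^\theta$ is a linear combination, with bounded coefficients, of ratios $Q_U(\theta')/Q_U(\theta)$ in which the fields on $S$ are changed to $\pm\frac12$. These correlations are therefore locally bounded, uniformly in $U$.

Fix $H$ and take $0<\theta<1$. By the gluing bound, $N^{-2}\log Q$ has the same limit for slabs and for $N\times N\times H$ boxes. This limit is analytic by Vitali's theorem. In the variables $\operatorname{artanh}\theta_x$ the Ising pressure is convex, so its derivatives converge. Consequently $\langle s_x\rangle^\theta_{U_{N,H}}$ converges to $\sup_U\langle s_x\rangle_U^\theta$, where $U$ ranges over regions in the first $H$ layers.

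Apply Lebowitz's inequality with $S=\{x\}$ to such a region and the slab. Let $N\to\infty$ along a subsequence, and then enlarge the region. Since $\langle s_T\rangle_U^\theta\ge\theta^T>0$, induction on $|T|$ shows that all bottom correlations have the same limit for slabs and for increasing regions. Vitali's theorem extends this to all $\theta$, including $0$.

For $\theta\ge0$, monotonicity lets us interchange suprema, so the limit as $H\to\infty$ is
$$\sup_{\Lambda\text{ finite}}\ \frac{\sum_{T\subset\Lambda}\theta^Tc_\omega(S\triangle T)}{\sum_{T\subset\Lambda}\theta^Tc_\omega(T)}.$$
This has the asserted symmetry. Vitali's theorem again completes the proof. ∎

**Lemma 3.** $\sum_{x\ne0}c_\omega(\{0,x\})=1$.

*Proof.* The sum is at most $1$ by (1). For the converse, consider the random pairing of $U_{N,H}$. Given all other vertices, the three choices at a vertex have relative weights $(1,1,1)$ or $(2,1,1)$. So each has probability at least $1/4$.

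The *column* at $x$ is the path through all copies of $B_x,A_x$. Whenever the trail from bottom stub $0$ enters a new column, it runs down that column and ends with conditional probability at least $4^{-2H}$. Its horizontal displacement is therefore tight as $N\to\infty$. By Lemma 2, it suffices to show that its probability of ending at the top tends to $0$ as $N\to\infty$ and then $H\to\infty$.

Follow the trail from each top stub, and mark the first edge of plane $z$ that it reaches, if any. These marks depend only on the layers above plane $z$. Their mean density $k_z$ increases with $z$, and $k_0$ is the probability in question.

Suppose $k_0\ge\varepsilon$, and choose $m$ with $\varepsilon m^2\ge2$. An $m\times m$ block of plane $z$ has at least two marks with probability at least $\varepsilon/2$. Conditionally, with probability at least $4^{-O(m)}$, two of them are joined by a prescribed path within layer $z$. Their trail then does not reach plane $z-1$. Summing over disjoint blocks gives $k_z-k_{z-1}\ge c(\varepsilon)>0$. Hence $H\le1/c(\varepsilon)$. ∎

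Let $S$ be an odd set of stubs in any region. The events "$S\setminus\{y\}$ is closed", for $y\in S$, partition the event that exactly one point of $S$ has its trail partner outside $S$. Thus $c=c_U$ satisfies
$$c(\emptyset)=1,\qquad\sum_{y\notin S}c(S\cup\{y\})\le\sum_{y\in S}c(S\setminus\{y\}).\tag{3}$$
This passes to pointwise limits by Fatou's lemma.

**Lemma 4.** *If a function $c$ on the finite even subsets of $\mathbb Z^2$ satisfies (3) and $c\ge c_\omega$, then $c=c_\omega$.*

*Proof.* For $c_U$, restrict the left sum in (3) to a finite window containing $S$. The deficit is at most the probability that some point of $S$ has its partner outside that window. Lemma 3 therefore gives equality in (3) for $c_\omega$. Now induct on the size of the set. ∎

## 3. Equal entropies force an extra symmetry

**Proposition 5.** *If $\delta=0$, then $c_{+++\cdots}(S)=c_{+++\cdots}(-S)$ for all $S$.*

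*Proof.* Let $\mu$ be a weak limit of the even-subgraph measures on growing 4H tori. By upper semicontinuity of entropy, it is a maximiser in (T2). Let $\nu_z$ be its marginal on layer $z$, including both adjacent planes, and let $\pi_z$ be its marginal on plane $z$. Writing $\mathsf h$ for $\mathbb Z^2$-entropy, put
$$f_z=\mathsf h(\nu_z)-\tfrac12\mathsf h(\pi_{z-1})-\tfrac12\mathsf h(\pi_z)+(\text{mean log-weight of }B_0,A_0\text{ in layer }z).$$
By submodularity of entropy, the pressure of 4H per horizontal site and per layer is at most $\frac14\sum_{z=1}^4f_z$.

Stack copies of $\nu_z$ and its mirror image alternately, making the two sides of each plane conditionally independent given that plane. This gives an invariant measure $\mu_z$ on Ih whose entropy plus mean log-weight per layer is $f_z$. If $\delta=0$, every $\mu_z$ is therefore a maximiser, and hence a Gibbs measure.

Fix a finite even set $S$, and let $\tau$ be the configuration on plane 1. Choose a finite edge set $\gamma$ within layer 2 whose odd-degree vertices are $\{B_x:x\in S\}$. Let $X$ be the factor by which the weight of layer 2 changes on toggling $\gamma$ and the edges $S$ of plane 1. Define $X'$ similarly for layer 1, using the vertices $A_x$. Both are positive local functions.

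In $\mu_2$, toggle $S$, $\gamma$ and the mirror image of $\gamma$. The Gibbs property and conditional independence give, for bounded $\varphi$,
$$\int\varphi(\tau\triangle S)\,d\pi_1=\int\varphi(\tau)\,\mathbb E_\mu[X\mid\tau]^2\,d\pi_1.$$
Using $\mu_1$ gives the same identity with $X'$. Hence $\mathbb E_\mu[X\mid\tau]=\mathbb E_\mu[X'\mid\tau]$. For finite $\Lambda\supset S$ we may therefore define
$$c^\Lambda(S)=\mathbb E_\mu[X\mid\tau\cap\Lambda=\emptyset]=\mathbb E_\mu[X'\mid\tau\cap\Lambda=\emptyset].$$
The conditioning event has probability at least $2^{-|\Lambda|}$ by the gluing bound.

On a torus, the first conditional expectation is $c_U(S)$, where $U$ is the torus with the edges $\Lambda$ cut and $S$ is placed on the upper stubs. Thus any subsequential limit $c^*$ of $c^\Lambda$, as $\Lambda\uparrow\mathbb Z^2$, satisfies (3).

Now work in $\mu_2$. Take a region $U$ above plane 1 that contains $\gamma$ and has its bottom stubs in $\Lambda$. Condition on $\tau\cap\Lambda=\emptyset$ and on all edges not internal to $U$. If the resulting stub set is $T$, the conditional mean of $X$ is
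$$c_U(S\cup T)/c_U(T)\ge c_U(S),$$
by (T1). So $c^*\ge c_\eta$, where $\eta=+-+-\cdots$. The same argument with $X'$ and $\mu_1$ gives $c^*\ge c_{\eta'}$, where $\eta'=-+-+\cdots$. By Lemma 4, $c_\eta=c_{\eta'}$. Equivalently, $c_\eta(S)=c_\eta(-S)$.

Finally, $c_\omega$ determines $c_{+\omega}$: attach a finite part of the new layer, sum over the connecting edges, and take the increasing limit. Hence $c_{+\eta}=c_{+\eta'}=c_\eta$. Prefixing any number of $+$ signs to $\eta$ therefore leaves $c_\eta$ unchanged. This gives $c_\eta\ge c_{+++\cdots}$, and Lemma 4 gives equality. ∎

The rest of the paper shows that the conclusion of Proposition 5 is false.

## 4. Cubic ice with a striped boundary

### 4.1 Setup

Assume that $c_{+++\cdots}$ is invariant under $x\mapsto-x$. The cubic half-space has the symmetry $(x_1,x_2)\mapsto(-x_2,-x_1)$. So $c_{+++\cdots}$ is also invariant under $x\mapsto\bar x=(x_2,x_1)$.

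The *row* of $x$ is $x_1+x_2$. In layer $z$, the vertices $B_x$ and $A_x$ have *levels* $2z-1$ and $2z$. Together they form a *cell*, denoted $(j,z)$ if its row is $j$. Each vertex has two *straight* edges along its column. It also has two *side* edges, to vertices of the other level in cells $(j\pm1,z)$.

The *forward* orientation directs straight edges upwards and side edges towards the smaller row:
$$B_x\to A_x,\qquad B_x\to A_{x-e_2},\qquad A_x\to B_{x-e_1},\qquad A_x\to B_x\text{ of the next layer}.$$
It is an ice state. Call an edge *occupied* if it points against this orientation, and *empty* otherwise. Occupied edges form a conserved forward flow. Let $\sigma_x\in\{0,1\}$ be the occupation of bottom stub $x$.

Weight the ice states of $U_{N,H}$ by $\exp\sum_x\Phi_x\sigma_x$. Write $\mathcal Z_H(\Phi)$ for the partition function and $\mathbb P$ for the measure. This corresponds to $i\theta_x=\tanh(\Phi_x/2)$ in (2).

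Let $L$ be large. We can choose $H>200L$, and then a large multiple $N\ge2L^2$ of $4L$, so that the following hold for all $\Phi$ that depend only on the row modulo $4L$ and satisfy $|\Phi|\le L^2$:
$$|\mathbb E\sigma_x\sigma_{x'}-\mathbb E\sigma_{\bar x}\sigma_{\bar x'}|\le L^{-20}\qquad(|x-x'|\le L),\tag{4}$$
$$N^{-2}\log\big(\mathcal Z_H(\Phi)/\mathcal Z_{H-1}(\Phi)\big)\ge\log(9/4)-1/L.\tag{5}$$
Indeed, by (2), local spin correlations determine local $\sigma$-correlations, so Lemma 2 gives (4). Integrating one-point functions shows that $N^{-2}\log(\mathcal Z_H(\Phi)/\mathcal Z_H(0))$ has a uniform iterated limit. Also $\mathcal Z_H(0)\ge(9/4)^{N^2}\mathcal Z_{H-1}(0)$ by (1). This gives (5).

Put $n=L^{-2}$. Choose $\Phi$ so that, with rows taken modulo $4L$,
$$\mathbb E\sigma_x=n\ \text{ on rows }1,\dots,2L,\qquad \mathbb E\sigma_x=1-n\ \text{ on the other rows}.$$
Every boundary pattern is possible, since whole columns may be occupied. So $\Phi$ exists and is unique by strict convexity. Uniqueness implies that it depends only on the row modulo $4L$, and that
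$$\Phi_{2L+1-j}=\Phi_j,\qquad\Phi_{1-j}=-\Phi_j.\tag{6}$$
The second identity uses reversal of all arrows. The first reflection shows that the mean net flow of arrows between rows $L$ and $L+1$ is zero in every layer.

Below, $C$ and $c$ denote positive constants independent of $L,H,N$.

### 4.2 Sources

For an integer combination $q$ of vertices, let $Z(q)$ be the total weight of orientations with in-degree $2+q(v)$ at each $v$. Let $\mathbb P_q$ be the associated measure. Put
$$u(v)=\frac{Z(v)}{Z(0)},\qquad \tilde u(v)=\frac{Z(-v)}{Z(0)},\qquad g(v,v')=\frac{Z(v+v')Z(0)}{Z(v)Z(v')}.$$
These are positive, as one sees by occupying suitable forward paths. The functions $u,\tilde u$ depend only on row and level. Write $u_j,\tilde u_j$ for their values at level 1.

**Lemma 6.**

* (a) *If $w,w'$ are distinct neighbours of $v$, then $u(v)\le u(w)+u(w')$, and likewise for $\tilde u$.*
* (b) *$u(v)\tilde u(v)\le4$ and $g(v,v')\le4$.*
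* (c) *For a path $\gamma$ from $v$ to $w$, $\ \mathbb P(\gamma\text{ is directed from }v\text{ to }w)\,u(w)\le4u(v)$.*
* (d) *For an edge or stub $e$ at $v$, $\ \mathbb P_{q+v}(e\text{ points out of }v)\le4\,\mathbb P_q(e\text{ points out of }v)$.*
* (e) *$\sqrt g$ satisfies the triangle inequality on distinct vertices, and $g(v,v)\le4g(v,v')$.*

*Proof.* If $v$ has in-degree 3, one of $wv,w'v$ points into $v$. Reversing it moves the source to that neighbour. This proves (a) for $u$, and the argument for $\tilde u$ is the same.

Attach all stubs to one new vertex $\infty$. The weighted in-degree generating polynomial is a product of linear forms with nonnegative coefficients, so it is stable. The same holds after deleting an edge. Apply a derivative $\partial^{\mathbf d}$ that leaves a nonzero quadratic form, with Hessian $(W_{ij})$. We claim the Ptolemy inequality
$$\sqrt{W_{ij}W_{kl}}\le\sqrt{W_{ik}W_{jl}}+\sqrt{W_{il}W_{jk}}.\tag{7}$$
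Perturb the four coordinate vectors to positive vectors $i,j,k,l$, and scale $i,j,k$ to have $W$-product 1 with $l$. By (T3), $\|x\|^2=-W(x,x)$ defines a seminorm on the $W$-orthogonal complement of $l$. Since $2W(i,j)=W(i,i)+W(j,j)+\|i-j\|^2$, Minkowski's inequality gives (7).

Let $Z_{ij}$ be the coefficient with exponent $\mathbf d+i+j$, so that $W_{ij}=(\mathbf d+i+j)!\,Z_{ij}$. Taking $j=i$ in (7) gives
$$Z_{ii}Z_{kl}\le4Z_{ik}Z_{il}\qquad(i\notin\{k,l\}).\tag{8}$$
If $\mathbf d$ has a negative entry, the left side is zero.

For suitable $\mathbf d$, the choices $(i,k,l)=(v,\infty,\infty)$ and $(\infty,v,v')$ give (b). The choice $(w,v,\infty)$ gives $Z(w)Z(v-w)\le4Z(v)Z(0)$. Reversing $\gamma$ shows that $Z(v-w)\ge Z(0)\mathbb P(\gamma\text{ directed})$, which proves (c).

For (d), let $e=vw$, with $w=\infty$ for a stub. Delete $e$ and use $(i,k,l)=(v,w,\infty)$. This gives
$$\mathbb P_{q+v}(\text{out})\,\mathbb P_q(\text{in})\le4\,\mathbb P_{q+v}(\text{in})\,\mathbb P_q(\text{out}),$$
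which implies (d).

Finally take $\mathbf d=2$ at every vertex except $\infty$. Then $W_{vv'}/(W_{v\infty}W_{v'\infty})$ is a fixed multiple of $g(v,v')$, with an extra factor $4/3$ when $v=v'$. So (7) with $l=\infty$ gives (e). ∎

Reversing a bottom stub gives $u_j\ge ne^{-\Phi_j}$ and $\tilde u_j\ge ne^{\Phi_j}$. With (b), this yields
$$\log u_j=-\Phi_j+O(\log L).\tag{9}$$

### 4.3 The field has no macroscopic jumps

**Lemma 7.** *For all $j$ and $1\le\ell\le L$, we have $|\Phi_j-\Phi_{j+\ell}|\le C\ell\log(eL/\ell)$.*

*Proof.* By reflection, it suffices to bound $\Phi_j-\Phi_{j+\ell}$. We work in the quotient graph of rows and levels. Put $H_0=100L$.

*Two paths.* Start a walk at level 1 in row $j+\ell$. At each step go straight up or sideways to the smaller row, with probabilities proportional to $u$. Stop on reaching row $j$ or layer $H_0+1$.

A complete path has at most $202L$ steps, of which at most $\ell$ are side steps. So there are at most $e^E$ such paths, where $E=C\ell\log(eL/\ell)$. By Lemma 6(a), an initial segment ending at $v$ has probability at most $u(v)/u_{j+\ell}$. On the most likely complete path, called *red*, we therefore have
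$$u\ge\alpha:=ne^{-\Phi_{j+\ell}-E}.$$
Similarly there is a *blue* path from level 1 in row $j$, moving up or to larger rows and stopped at row $j+\ell$ or layer $H_0+1$, on which
$$\tilde u\ge\beta:=ne^{\Phi_j-E}.$$
Put $\Delta=\log(\alpha\beta/4)$. It suffices to rule out $\Delta\ge48\ell+2\log L$, so assume this.

*The paths share no cell.* They share no vertex, by Lemma 6(b). Suppose a cell has a vertex $v$ with $u(v)\ge\alpha/2$ and a vertex $v'$ with $\tilde u(v')\ge\beta/2$. Then $u(v')\le8/\beta$, so Lemma 6(a) shows that both side neighbours of $v$ have $u\ge u(v)-2\alpha e^{-\Delta}$. Similarly, the side neighbours of $v'$ have $\tilde u\ge\tilde u(v')-2\beta e^{-\Delta}$.

Starting from a shared cell, we can iterate this across $4L+1$ rows. The $B$-vertices of that layer then alternately satisfy $u\ge\alpha/2$ and $\tilde u\ge\beta/2$. But rows $L$ and $L+1$ have equal values of $u$ by reflection, which contradicts Lemma 6(b).

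It follows that both paths reach layer $H_0+1$, and that in every layer the blue rows are smaller than the red rows.

*A flux contradiction.* Let $\Omega$ consist of rows $j,\dots,j+\ell$ in layers $1,\dots,H_0$. Let $f_0$ be $\Delta^{-1}\log(\beta u/4)$ truncated to $[0,1]$. It is 0 on the blue path and 1 on the red path. In each layer, let $f=0$ on all rows up to the largest blue row, let $f=1$ from the smallest red row onwards, and let $f=f_0$ in between.

On every edge of $\Omega$, with at most $6\ell$ exceptions, either $f$ is constant or $f=f_0$ at both ends. Indeed, each side step of either path creates at most one vertical exception and two side exceptions.

Put $J(v,w)=\mathbb P(v\to w)-\mathbb P(w\to v)$. This flow is divergence-free, so
$$\sum_{vw\subset\Omega}J(v,w)(f(v)-f(w))=-\sum_{v\in\Omega,\,w\notin\Omega}f(v)J(v,w).\tag{10}$$
On the right, the top and bottom contribute at most $2(\ell+1)$, and the side where $f=0$ contributes nothing. The side where $f=1$ contributes its net flux. This is at most $8L$ by conservation, since a cut with zero flux lies within $4L$ rows. So (10) is at most $12L$.

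On a non-exceptional edge with $f(v)-f(w)=t>0$, Lemma 6(c) gives $\mathbb P(w\to v)\le4e^{-\Delta t}$. Its term on the left of (10) is therefore at least $t-3/\Delta$. Each layer contributes at least 1 to $\sum|f(v)-f(w)|$, and $\Omega$ has at most $8\ell H_0$ edges. So (10) is at least
$$H_0-24\ell H_0/\Delta-12\ell\ge38L,$$
a contradiction. ∎

By (6) and Lemma 7, $\Phi_1=O(\log L)$ and $|\Phi|\le CL$. So (4) and (5) apply to our field.

## 5. A frozen window

Put $\lambda=3/5$, $\kappa=\log(5/3)$ and $R=\lfloor L^{1/4}\rfloor$. Since $\lambda(1+\lambda)<1$,
$$\sum_\gamma\lambda^{\#\text{side edges of }\gamma}\le C,\tag{11}$$
where $\gamma$ ranges over the forward paths from a given vertex that stay in its layer.

Let $m_z(k)$ be the occupation probability of an edge of plane $z$ in row $k$. Let $d_z(k)$ be the expected number of occupied forward side edges leaving a cell $(k,z)$, and put $D_z=d_1+\dots+d_z$. Conservation gives
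$$D_z(k)+\sum_{k\le i<j}m_z(i)=D_z(j)+n(j-k)\qquad(1\le k\le j\le L+1).\tag{12}$$
Zero net flow between rows $L$ and $L+1$ means that $d_1(L+1)=1$.

**Lemma 8.** *Some $j\in[3,L]$ satisfies $\lambda^ju_j\ge e^{0.29L}$.*

*Proof.* Let $F$ be the configuration of layer 1, including planes 0 and 1, and let $\sigma'$ be its restriction to plane 1. Let $\Psi(\sigma')$ count the extensions through the remaining layers. The Gibbs variational formula gives
$$\log\mathcal Z_H=\operatorname{Ent}(F)+\mathbb E[\Phi\cdot\sigma+\log\Psi(\sigma')],\qquad
\log\mathcal Z_{H-1}\ge\mathbb E[\Phi\cdot\sigma'+\log\Psi(\sigma')].$$

The layer splits into $N/L$ strips of $L$ rows, all equivalent under symmetries. Consider rows $1,\dots,L$. The edges entering this strip in the forward direction have total entropy $O(N)$. The number $k$ of occupied ones has mean $O(N)$.

Given these edges, the occupied edges of the strip decompose into $k$ forward paths with known starting points. By (11), the sum of $\lambda^{\#\text{occupied side edges}}$ over all possible configurations is at most $C^k$. The entropy of the strip is therefore at most $\kappa N\sum_{j=1}^Ld_1(j)+O(N)$. Now (5) gives
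$$L\log(9/4)\le\kappa\sum_{j=1}^Ld_1(j)+\sum_{j=1}^L\Phi_j\,(n-m_1(j))+O(1).$$

By (12), $d_1(1)+\sum_{j=1}^Lm_1(j)=1+1/L$ and $d_1(j)\le d_1(1)+\sum_{i<j}m_1(i)$. Also $n\sum_{j=1}^L|\Phi_j|=O(1)$. Therefore
$$\sum_{j=1}^Lm_1(j)(-\Phi_j-\kappa j)\ge L\log(27/20)-O(1).$$
Since $\log(27/20)>0.3$, the claim follows from (9). The row cannot be 1 or 2, because $u_1,u_2\le L^C$. ∎

**Lemma 9.** *There is $j_*\in[3,L]$ with $\lambda^{j_*}u_{j_*}\ge e^{0.28L}$ such that every edge incident with rows $1,\dots,j_*-1$ in layers $1,\dots,R$ is occupied with probability $O(R/L)$.*

*Proof.* Let $u_z^*(k)$ be the larger value of $u$ in cell $(k,z)$, and put $b_z(k)=\lambda^ku_z^*(k)$. We need three estimates, for rows at most $L$ and $z\le R+1$.

**(i)** *For $j\ge2$, $\ b_z(j)\le C\max\{b_z(2),\ \max_{3\le k\le j}b_{z+1}(k)\}$.*

Iterate Lemma 6(a) with the two forward neighbours, until row 2 or the next layer is reached. Then use (11).

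**(ii)** *If $2\le j<j'$ and $d_z(j+1)-\sum_{j<k<j'}m_{z-1}(k)\ge1/L$, then $b_z(j')\le CL^2b_z(j)$.*

Decompose the occupied flow into paths. Trace the occupied side edges leaving row $j+1$ backwards, until they enter from below or reach row $j'$. By hypothesis, at least $N/L$ of them reach row $j'$ on average. By (11) and translation invariance along rows, some forward path from row $j'$ to row $j$ within layer $z$ is fully occupied with probability at least $c\lambda^{j'-j}/L$.

Lemma 6(c) gives $u\le CL\lambda^{j-j'}u_z^*(j)$ along this path. If $v_k$ is a path vertex in row $k$, Lemma 6(a) gives $u_z^*(k)\le u(v_k)+u_z^*(k-1)$. Summing over $k$ proves (ii).

**(iii)** *If $j\ge3$ and $D_{z-1}(j)\le3R/L$, then every edge incident with rows $1,\dots,j-1$ in layers below $z$ is occupied with probability $O(R/L)$. Moreover $b_z(2)\le L^C$ and $u_z^*(j)\le L^Cu_j$.*

The first assertion follows from (12) and conservation at each vertex. In a row $1\le k<j$, the column up to the $B$-vertex of layer $z$ is thus empty with probability at least $1/2$. Lemma 6(c) gives $u\le8u_k$ at its $B$-vertices. By Lemma 6(a), each $A$-vertex in these rows is bounded using two neighbouring $B$-vertices in these rows. In row $j$, apply Lemma 6(a) repeatedly, using the neighbour below and the side neighbour in row $j-1$. Finally, consecutive $u_k$ differ by factors at most $L^C$, by Lemma 7 and (9). This proves (iii).

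We now construct $j_z\in[3,L]$, for $1\le z\le R+1$, with
$$D_{z-1}(j_z)\le3(z-1)/L,\qquad b_z(j_z)\ge e^{0.29L}L^{-3(z-1)}.$$
Lemma 8 supplies $j_1$. Given $j_z$, let $j$ be the largest index in $[2,j_z]$ with $D_z(j)\le(3z-1)/L$, or let $j=2$ if there is none. If $j<j_z$, then (12) gives
$$d_z(j+1)-\sum_{j<k<j_z}m_{z-1}(k)\ge D_z(j+1)-D_{z-1}(j_z)-nL\ge1/L.$$
So (ii) shows that $b_z(j)\ge b_z(j_z)/(CL^2)$ in every case. This is exponentially large, while $b_z(2)\le L^C$ by (iii). Hence $j\ge3$, and (i) supplies $j_{z+1}\in[3,j]$ with the required lower bound. By (12), $D_z(j_{z+1})\le D_z(j)+nL\le3z/L$.

Take $j_*=j_{R+1}$ and apply (iii). ∎

In this frozen zone a source can be moved almost exactly. Suppose $q(v)=0$, and let $w$ range over the two forward neighbours of $v$. With a source at $v$, the number of occupied edges $vw$ is one more than the number of occupied backward edges at $v$. For any event $\mathcal E$ not involving the edges $vw$, reversing an occupied edge $vw$ gives
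$$0\le\sum_wZ(q+w;\ vw\text{ empty},\ \mathcal E)-Z(q+v;\mathcal E)\le Z(q+v;\ \text{a backward edge at }v\text{ is occupied}).$$
If each edge at $v$ is occupied with $\mathbb P_q$-probability at most $\zeta\le1/8$, Lemma 6(d) now yields
$$Z(q+v;\mathcal E)=\sum_wZ(q+w;\mathcal E)+O(\zeta)\,Z(q+v).\tag{13}$$

**Lemma 10.** *Along a subsequence of $L$, there are $y\in(0,3/5]$ and intervals of $\lfloor\sqrt R\rfloor$ rows in $[1,j_*-1]$ on which $u_{j-1}/u_j\to y$ uniformly.*

*Proof.* Put $t_j=u_{j-1}/(u_{j-1}+u_j)$. We first show that
$$t_{j+1}\le t_j+C/R\qquad(2R+1<j<j_*-1).\tag{14}$$
Iterate (13), with $q=0$, for $2R$ steps. Separate the $R$ steps taken from $B$-vertices, each of which lowers the row by 0 or 1. This gives
$$u_j=(1+O(R^2/L))\,\hat u_j,\qquad\hat u_j=\sum_m\binom Rm\varphi(j-m),$$
for a nonnegative function $\varphi$ independent of $j$. Let $m$ have the distribution given by the terms of $\hat u_j$. Jensen's inequality gives
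$$\frac{\hat u_j+\hat u_{j+1}}{\hat u_j}\ge\mathbb E\frac{R+1}{m+1}\ge\frac{R+1}{\mathbb Em+1},\qquad
\frac{\hat u_j+\hat u_{j-1}}{\hat u_j}\ge\mathbb E\frac{R+1}{R+1-m}\ge\frac{R+1}{R+1-\mathbb Em}.$$
Thus $\hat t_{j+1}\le(\mathbb Em+1)/(R+1)\le\hat t_j+1/(R+1)$, which proves (14).

By Lemma 7 and (9), fix $\varepsilon>0$ such that $\log u_j$ varies by at most $L/50$ over any $3\varepsilon L$ rows. Lemma 9 implies that $j_*>3\varepsilon L$, and that $\log u_j-\kappa j$ rises by at least $0.2L$ across $[\varepsilon L,j_*-\varepsilon L]$. Since $\kappa+0.2>\log2$, some $j_0$ in this interval has $t_{j_0}\le1/3$.

Let $I=[j_0,j_0+\varepsilon L/2]$. If $t$ exceeds $3/8$ on $I$, let $j_1$ be the first row where it does. Otherwise choose $j_1$ in the second half of $I$ with $u_{j_1}/u_{j_1-1}\le e^{1/\varepsilon}$, which is possible by the choice of $\varepsilon$. In either case (14) shows that $c\le t_j\le3/8$ on the $cR$ rows preceding $j_1$, for a small constant $c$.

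On these rows, $t_j-Cj/R$ is nonincreasing with bounded total decrease. So some block of $\lfloor\sqrt R\rfloor$ rows has oscillation of $t$ at most $O(R^{-1/2})$. Pass to a subsequence. ∎

## 6. Two sources break the symmetry

Let $k_L$ be the centre of the interval in Lemma 10. Translate any row within $\log^3L$ of $k_L$ to row 0, and let $L\to\infty$ with vertices fixed in the resulting half-space. The limits below hold for every such choice of rows, and hence uniformly over them.

### 6.1 The limiting equations

By (13), $u/u_0$ is bounded at each fixed vertex. Every subsequential limit satisfies $u(v)=\sum_wu(w)$ over forward neighbours, and equals $y^{-j}$ at level 1.

At level 2 the solutions are $y^{-j}/(1+y)+\text{const}\cdot(-1)^j$. Nonnegativity as $j\to-\infty$ forces the constant to vanish. Continuing upwards, we find that $u(w)/u(v)\to p(v,w)$ on each forward edge. Here $p$ is the forward random walk that takes a side step with probability
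$$a=\frac y{1+y}\ \text{ from a }B\text{-vertex},\qquad b=y(1+y)\ \text{ from an }A\text{-vertex}.$$
Note that $0<a<b<1$.

Write $v\preceq w$ if there is a forward path, possibly trivial, from $v$ to $w$. *For any $v$, the walk from any vertex eventually enters $\{w:v\preceq w\}$, almost surely.* Indeed, the displacement between two vertices of the same type is an integer combination of the four steps, with equal total coefficients on $A$-steps and $B$-steps. The walk uses each step infinitely often, so eventually all four coefficients of its displacement from $v$ are positive.

**Lemma 11.** *Let $e$ be a bottom stub, or a forward edge whose tail $v$ satisfies $v'\not\preceq v$. Then $\mathbb P_{v'}(e\text{ occupied})\to0$.*

*Proof.* Let $f(w)$ be a subsequential limit of $\mathbb P_w(e\text{ occupied})$. By (13), $f$ is $p$-harmonic except at the tail of $e$. By Lemma 6(d), it vanishes at the head of $e$, and hence at every vertex reachable from the head. The walk from $v'$ avoids the tail and eventually enters that set. Since $f$ is bounded, $f(v')=0$. ∎

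We may now apply (13) with $q=v'$. Also, if $w,w'$ are the forward neighbours of $v$, then $Z(2v)=Z(w+w';\ vw,vw'\text{ empty})$. By Lemmas 11 and 6(d), $g$ therefore satisfies the following equations up to factors $1+o(1)$:
$$G(v,v')=\sum_wp(v,w)\,G(w,v')\qquad\text{if }v'\not\preceq v,\tag{15}$$
$$G(v,v)=p(v,w)\,p(v,w')\,G(w,w').\tag{16}$$

From now on $B_x$ means a vertex of layer 1. Reversing bottom stubs and using the same two lemmas gives
$$g(B_x,B_{x'})=(1+o(1))\,n^{-2}\,\mathbb E\sigma_x\sigma_{x'}\qquad(x\ne x'\text{ fixed}).\tag{17}$$
For arbitrary distinct $x,x'$ in these rows, Lemma 6(d) alone gives $\mathbb E\sigma_x\sigma_{x'}\le(1+O(n))n^2g(B_x,B_{x'})$.

We need to know that $g$ is not too small. Among $2L^2$ consecutive bottom stubs of a row, the number $X$ of occupied ones has mean 2. So $\mathbb EX(X-1)\ge2$, and some pair has $g\ge1/4$. The triangle inequality and translation invariance along the row give
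$$g(B_{x+e_1},B_{x+e_2})\ge n^2/16.\tag{18}$$

To obtain a translation-invariant limit, put $k_L$ at row 0 and define
$$g_L(v,v')=\sum_{|k|\le\log^3L}e^{-|k|/\log L}\,g(v+ke_1,v'+ke_1),\qquad
\Theta_L=g_L(B_0,B_{e_1})+g_L(B_0,B_{e_2}).$$
By Minkowski's inequality, $g_L$ satisfies Lemma 6(e). Thus $\Theta_L\ge cL^{-4}$ by (18). Since $g\le4$, a fixed horizontal translation changes $g_L$ by a factor $1+o(1)$ and an additive error $o(\Theta_L)$.

The triangle inequality now bounds $g_L/\Theta_L$ on each fixed pair at level 1. For any vertex $w$, choose $v'$ at level 1 in a smaller row. Applying (15) along the column below $w$ bounds $g_L(w,v')/\Theta_L$. The triangle inequality then bounds every fixed pair.

Let $G$ be a subsequential limit of $g_L/\Theta_L$. Call a function a *solution* if it is nonnegative, symmetric in its two arguments, horizontally invariant, and satisfies (15)–(16). Then $G$ is a solution. By the triangle inequality, it grows at most quadratically on the first two layers. By (4) and (17),
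$$h(r):=G(B_0,B_r)\quad\text{satisfies}\quad h\not\equiv0,\qquad h(r)=h(\bar r).\tag{19}$$

### 6.2 No such solution exists

Let $\mathsf S$ shift both arguments up one layer, and write $\mathsf Sh(r)=(\mathsf SG)(B_0,B_r)$. Let $\xi$ be the horizontal displacement of the walk from $B_0$ on first reaching layer 2. With $\xi'$ an independent copy, put $Kf(r)=\mathbb Ef(r+\xi'-\xi)$.

The number $\ell$ of $B$-steps made in layer 1 is geometric, with $\mathbb P(\ell>m)=b^m$. We have $-\xi_1=\ell-1$, and $-\xi_2$ is binomial with parameters $\ell,a$. Hence $\xi'-\xi$ has exponential tails and full support in $\mathbb Z^2$, and
$$\operatorname{Var}\xi_1-\operatorname{Var}\xi_2=\frac{(1-a)(b-a+2ab)}{(1-b)^2}>0.\tag{20}$$

**Step 1: crossing one layer.** We claim that
$$0\le K\mathsf Sh(r)-h(r)\le Ce^{-c|r|},\qquad h(0)\le\tfrac12K\mathsf Sh(0).\tag{21}$$

Run independent walks from $B_0$ and $B_r$, stopping each on reaching layer 2. When their positions differ, move an unfinished walk that is not reachable from the other. Such a walk exists, because the forward graph is acyclic and layers never decrease. When unfinished walks coincide, move both.

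By (15), moves of the first kind preserve the expectation of $G$. By (16), moves of the second kind at least double it. Quadratic growth and exponential tails justify optional stopping. This gives the first and last inequalities in (21). It also bounds $K\mathsf Sh-h$ by the expected terminal value of $G$ on the event that the paths meet. That quantity is exponentially small in $|r|$, which proves (21). The same argument applies to every solution bounded by $G$.

**Step 2: $\mathsf Sh=h$.** We use a moment decomposition, in the spirit of the Choquet–Deny theorem.

The quantity $\text{level}-2x_1$ increases by 1 along every forward edge; call it *time*. Call two distinct vertices of equal time *synchronous*. Moving the earlier vertex by (15), and using (16) if the two meet, expresses any value of a solution as a finite nonnegative combination of synchronous values.

From a synchronous pair, (15) lets us move the two vertices alternately. Two straight steps each move the pair up one layer. So there is $C_0$ such that $\mathsf SG'\le C_0G'$ for every solution $G'$. Thus $C_0-\mathsf S$ maps solutions to solutions, as does $\mathsf S$.

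By Hausdorff's moment theorem, there are unique positive measures $\nu_{v,v'}$ on $[0,C_0]$ with
$$\mathsf S^zG(v,v')=\int t^z\,d\nu_{v,v'}(t).$$
By uniqueness, $G_I(v,v')=\nu_{v,v'}(I)$ is a solution for each interval $I$. It satisfies $G_I\le G$ and $\mathsf SG_I=\int_It\,d\nu$. Let $h_I$ be its restriction to level 1, and fix any small $\varepsilon>0$.

For $I=[0,1-\varepsilon]$, Step 1 gives $h_I\le(1-\varepsilon)Kh_I$. So $h_I\le(1-\varepsilon)^kK^kh$ for all $k$. Quadratic growth forces $h_I=0$.

Now let $I=[1+\varepsilon,C_0]$. With probability at least $1/2$, the walk climbs $k$ layers within $Ck$ steps. It then has $O(k^2)$ possible displacements. So two independent walks do this with equal displacement with probability at least $c/k^2$. If $|r|$ is large compared with $k$, these paths cannot meet, and (15) gives
$$h_I(r)\ge ck^{-2}(1+\varepsilon)^kh_I(r).$$
Taking $k$ large, we conclude that $h_I(r)=0$ for all large $r$. In particular, $G_I$ vanishes on a synchronous pair $(B_0,B_{me_2})$.

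The difference of a synchronous pair lies in the rank-two lattice generated by $e_2$ and by $e_1$ plus one layer. A joint step from $B$-vertices can change this difference by zero or by $\pm$ the first generator. A joint step from $A$-vertices does the same with the second generator. Since $\mathbb Z^2\setminus\{0\}$ is connected, we can reach an upward translate of any synchronous pair, up to horizontal translation, without the vertices meeting. Zeros of $G_I$ propagate along these moves by (15). As $G_I\le\mathsf SG_I$, the function $G_I$ vanishes on all synchronous pairs, and hence everywhere.

The measures at level 1 are therefore concentrated at $t=1$, so $\mathsf Sh=h$.

**Step 3: the contradiction.** Put $\psi=Kh-h$. By Steps 1 and 2, $\psi$ is nonnegative and decays exponentially. Also $\psi(0)\ge\frac12Kh(0)>0$, since $h\not\equiv0$ and $K$ has full support.

Let $\bar K$ and $\bar\psi$ be obtained by exchanging the two coordinates. By (19), $\bar\psi=\bar Kh-h$. Convolutions commute, so
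$$(\bar K-1)\psi=(K-1)\bar\psi.$$
Multiply by $r_1^2$ and sum over $r\in\mathbb Z^2$. Both kernels have mean zero, so
$$2\operatorname{Var}(\xi_2)\sum_r\psi(r)=2\operatorname{Var}(\xi_1)\sum_r\psi(r).$$
This contradicts (20).

Hence $c_{+++\cdots}$ is not invariant under $x\mapsto-x$. By Proposition 5, $\delta>0$, and Theorem 1 is proved. ∎
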